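\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}\def\eps{\varepsilon}
\def\bA{\mathbb A}\def\bC{\mathbb C}\def\bP{\mathbb P}
\def\bQ{\mathbb Q}\def\bZ{\mathbb Z}\def\cO{\mathcal O}
\def\ord{\operatorname{ord}}\def\Aff{\mathrm{Aff}}

\begin{document}
\title{Enumerative Galois theory for quintics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R32 (primary); 11C08, 11G35, 14G05 (secondary)}
\keywords{Galois theory, quintics, Bombieri--Lang, Fujita invariant}

\begin{abstract}
We prove that the monic, irreducible integer quintics of height at most $H$ whose Galois group is not $S_5$ number $\kappa H^{7/4}+O(H^{7/4-\delta})$, where $\kappa=4.77\ldots$ and $\delta>0$. Almost all of them are de Moivre quintics, and so are solvable by radicals. When the leading coefficient is free, each of $A_5$, $F_{20}$, $D_5$ and $C_5$ occurs $H^{2+o(1)}$ times. The upper bounds use the uniform Bombieri--Lang theorem.
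\end{abstract}
\maketitle

\section{Introduction}

The \emph{height} of a polynomial $f\in\bZ[X]$ is the largest absolute value of its coefficients. When polynomials of degree $n$ are ordered by height, the Galois group $G_f$ is almost always $S_n$. We determine the number and the typical shape of the irreducible exceptions in degree five.

\subsection{Van der Waerden's problem}

Let $E_n(H)$ count the monic, irreducible $f\in\bZ[X]$ of degree $n$ and height at most $H$ with $G_f\ne S_n$. Van der Waerden \cite{vdW} predicted that these are rarer than the reducible polynomials, which have order $H^{n-1}$ for $n\ge3$. Chow and Dietmann \cite{CD1} proved this for $n=3,4$, and Bhargava \cite{Bha} showed that $E_n(H)\ll H^{n-1}$ in general. Power savings have since been obtained by Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin and Shusterman, and by Entin; see \cite[\S1.1]{BP}. Using the uniform Bombieri--Lang theorem of Alp\"oge et al., Ben-Porath \cite{BP} proved that $E_n(H)\ll H^{\lceil n/2\rceil+1}$ for $n\ge6$.

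The true order of $E_n(H)$ is $H(\log H)^3$ for $n=3$ and $H^2(\log H)^2$ for $n=4$; again see \cite[\S1.1]{BP}. For quintics, the best bounds that we know of are
\[
H^{3/2}\ll E_5(H)\ll H^{7/2}\log H,
\]
due respectively to Bary-Soroker, Ben-Porath and Matei \cite{BBM} and to Entin. We prove an asymptotic formula.

\begin{thm}\label{main}
For some $\delta>0$ we have
\[
E_5(H)=\kappa H^{7/4}+O(H^{7/4-\delta}),\qquad
\kappa=\frac{4(1+\sqrt2)\,\Gamma(1/4)^2}{15\sqrt\pi}=4.77\ldots.
\]
\end{thm}

The main term comes from the \emph{de Moivre quintics}
\begin{equation}\label{dM}
(X+c)^5-5u(X+c)^3+5u^2(X+c)+t.
\end{equation}
Their roots are $-c+\zeta^jr+\zeta^{-j}r'$, where $\zeta$ is a primitive fifth root of unity, $rr'=u$ and $r^5+r'^5=-t$. They are easy to count, so the substance of Theorem \ref{main} is the following.

\begin{thm}\label{structure}
For some $\delta>0$, all but $O(H^{7/4-\delta})$ of the quintics counted by $E_5(H)$ are de Moivre quintics.
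\end{thm}

\subsection{Specific groups}

The proper transitive subgroups of $S_5$ are $A_5$, the Frobenius group $F_{20}$, the dihedral group $D_5$ and the cyclic group $C_5$. Let $N_G(H)$ be the contribution of $G$ to $E_5(H)$. Chow and Dietmann \cite{CD2} asked how many irreducible quintics are solvable by radicals, and gave the bound $O(H^{3.91})$. We answer their question.

\begin{thm}\label{solvable}
For some $\delta>0$, there are $\kappa H^{7/4}+O(H^{7/4-\delta})$ monic, irreducible integer quintics of height at most $H$ that are solvable by radicals. The same formula holds for $N_{F_{20}}(H)$.
\end{thm}

Define $N_G^*(H)$ in the same way as $N_G(H)$, but allowing any non-zero leading coefficient. Here we find the exponent for every group.

\begin{thm}\label{binary}
For $G\in\{A_5,F_{20},D_5,C_5\}$ we have $H^2\ll N_G^*(H)\ll_\eps H^{2+\eps}$.
\end{thm}

In the monic case we do not determine the exponents of the other groups. For $A_5$ and $D_5$, the position is now
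\[
H^{3/2}\ll N_G(H)\ll H^{7/4-\delta}.
\]
Our proof does not give a numerical value for $\delta$.

\subsection{Differential forms and symmetry}

Our only diophantine input is the following statement. Ben-Porath deduces it from the uniform Bombieri--Lang theorem and a lemma of Davidson and Wooley. We note that the proof of the former is at present available as a Lean formalisation; see \cite[Theorem 2.16 and Remark 2.17]{BP}.

\begin{thm}[{\cite[Proposition 3.6]{BP}}]\label{BL}
Let $W$ be a geometrically irreducible affine variety, and $\pi:W\to\bA^N$ a finite morphism, both over $\bQ$. Suppose that $k$ integral linear forms in the coordinates of $\pi$, where $1\le k<\dim W$, define a dominant map to $\bA^k$ whose geometric generic fibre is irreducible and of general type. Then, outside some proper closed subset, there are $O(H^k)$ points $w\in W(\bQ)$ with $\pi(w)\in\bZ^N\cap[-H,H]^N$.
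\end{thm}

As in \cite{BP}, this reduces the problem to finding pluricanonical forms with small poles on the subvarieties of $\bA^5/G$. We take two further ideas from that paper: auxiliary variables that remove rounding losses, and contraction of the volume form in the roots.

To reach sharp exponents, we first enlarge each subvariety until it is invariant under affine changes of variable, or under all M\"obius transformations in the non-monic problem. For Theorem \ref{binary} this leaves only curves of moduli. In the monic problem there are also surfaces of moduli. The conormal direction to such a surface is a quadratic polynomial $\psi$. We prove one estimate that improves as the height of $\psi$ grows and another that worsens, and they balance just below $7/4$. The Ax--Lindemann theorem for abelian surfaces rules out a double root of $\psi$.

The arithmetic of $\bQ$ also matters. There are $\gg H^2$ monic integer quintics with derivative $5(X^2+6aX+6b)^2$ and height at most $H$. They fail to contribute to $E_5(H)$ only because their discriminant is five times a square.

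\subsection*{Organisation}
In \S\ref{forms} we reduce the upper bounds to two geometric propositions. The one needed for Theorem \ref{binary} is proved in \S\ref{bin}, and the one needed for Theorem \ref{structure} in \S\S\ref{three}--\ref{four}. The main term and the lower bounds are obtained in \S\ref{lower}.

\subsection*{Notation}
Implied constants may depend on $\eps>0$ and on the varieties in question. We write $\Delta$ for the discriminant, $x_+=\max\{x,0\}$, and $\Aff$ for the group of affine maps of the line. Valuations are extended to algebraic extensions without comment.

\section{From points to forms}\label{forms}

\subsection{Slopes}

Let $K$ be the function field of a complex variety of dimension $r\ge1$. A \emph{prime} of $K$ is a valuation $v=\ord_E$, where $E$ is a prime divisor on a smooth projective model. A \emph{form} is a formal root $\sigma=s^{1/m}$ of a non-zero rational $m$-canonical form $s$. Its logarithmic order at $v$ is
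\[
A(\sigma)=1+m^{-1}\ord_E(s),
\]
and we extend this by homogeneity to positive multiples of $v$. By the Hurwitz formula, $A(\sigma)$ is unchanged when $v$ is extended to a finite extension of $K$. A wedge of logarithmic differentials has $A\ge0$, so
\begin{equation}\label{wedge}
A(dg_1\wedge\cdots\wedge dg_r)\ge v(g_1)+\cdots+v(g_r).
\end{equation}
The left side is positive if no $g_i$ has a pole. The restriction of a prime to a subfield is trivial or a positive integer multiple of a prime. A form $\sigma_0$ on the subfield is a wedge of logarithmic differentials times a function of order $A(\sigma_0)$, read as $0$ in the trivial case.

Let $W$ be an irreducible affine variety with a finite map $\pi$ to $\bA^N$. For a prime $v$ of $\bC(W)$, put $h=\max_j(-v(\pi_j))_+$. Call $v$ \emph{finite} if $h=0$, and \emph{infinite} otherwise. We say that $\sigma$ has \emph{slope at most} $t\ge0$ if
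\[
A(\sigma)\ge1\ \text{ at finite primes},\qquad A(\sigma)\ge-th\ \text{ at infinite primes}.
\]
Let $a(W)$ be the infimum of the slopes of forms on $W$. Passing to a finite cover does not increase it.

A \emph{model} of $W$ is a smooth projective model $\mathcal X$ on which $\pi$ extends to a morphism to $\bP^N$, and on which the pullback $L$ of the hyperplane at infinity has simple normal crossing support $\partial$. The form $\sigma$ has slope at most $t$ if and only if $\operatorname{div}\sigma+\partial+tL\ge0$. As $L$ is big, we have $a(W)\le t$ if and only if $K_{\mathcal X}+\partial+tL$ is pseudoeffective. Thus $a(W)$ is a logarithmic Fujita invariant. Since $\partial$ has finitely many components, a form of slope at most $t>0$ with $A(\sigma)>-th$ at every infinite prime shows that $a(W)<t$.

Finally, let $\sigma$ have slope at most $t$ on $W$, and let $g_1,\ldots,g_m$ be a transcendence basis of a function field $K$ over $\bC(W)$. At any prime of $K$,
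\begin{equation}\label{product}
A(dg_1\wedge\cdots\wedge dg_m\wedge\sigma)\ge-th-\sum_i(-v(g_i))_+.
\end{equation}
If $h=0$ and no $g_i$ has a pole then the left side is at least $1$, since the form is regular on $\bA^m\times(\mathcal X\setminus\partial)$.

\begin{lemma}\label{count}
Let $W$ be a geometrically irreducible affine variety of positive dimension, and $\pi:W\to\bA^N$ a finite morphism, both over $\bQ$. Outside a proper closed subset depending on $\eps$, there are $O(H^{a(W)+\eps})$ points $w\in W(\bQ)$ with $\pi(w)\in\bZ^N\cap[-H,H]^N$.
\end{lemma}

\begin{proof}
Let $\sigma$ have slope at most $t$, put $k=\lceil t\rceil+3$, and let $d$ be a large integer. Let $m$ be the largest integer with $t'=t+(m+1)/d<k$, so that $m\ge d>k$. Equip $W\times\bA^m$ with the coordinates $(\pi,u_1,\ldots,u_m,u_1^d,\ldots,u_m^d)$, and write $h'$ for their largest pole order.

The form $du_1\wedge\cdots\wedge du_m\wedge\sigma$ is regular at finite primes. At an infinite prime we claim that its order $A-1$ is at least $-t'h'$. If some $u_i$ has a pole then $h'\ge d$, and \eqref{product} gives $A-1\ge-th'-mh'/d-h'/d$. Otherwise $A-1\ge-(t+1)h'$. This proves the claim.

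On a model $\mathcal X$ of the product, $K_{\mathcal X}+t'L$ is therefore effective. By Bertini's theorem and adjunction, $k$ general hyperplanes cut out an irreducible variety of general type. Theorem \ref{BL} gives $O(H^k)$ points off the zero set of some non-zero $P\in\bQ[W][u_1,\ldots,u_m]$. Each $w$ at which the coefficients of $P$ do not all vanish has $\gg H^{m/d}$ such lifts. There are thus $O(H^{k-m/d})$ of these $w$, and $k-m/d\le t+2/d$.
\end{proof}

\subsection{Symmetry}

The next lemma is a logarithmic version of a standard fact about covering families, compare \cite{LTT}.

\begin{lemma}\label{sweep}
Let a connected algebraic group $\mathcal G$ act on a variety $Y$ that is finite over $\bA^N$, compatibly with an action on $\bA^N$ by affine maps. Let $W\subseteq Y$ be closed, irreducible and of positive dimension, and let $W'$ be the closure of $\mathcal GW$. Then $a(W)\le a(W')$.
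\end{lemma}

\begin{proof}
Choose a smooth, irreducible, locally closed $T\subseteq\mathcal G$ such that $T\times W\to W'$ is dominant and generically finite. After shrinking $T$, it has a nowhere vanishing volume form $\mu$. Let $\mathcal X$ be a model of $W$. Pull a form of slope at most $t$ back from $W'$ to $T\times\mathcal X$, and write it as $\mu\wedge\sigma_g$. Along a prime divisor of $T\times\mathcal X$, the vectors $\pi(w)$ and $\pi(gw)$ have the same pole order. The polar divisor of $\mu\wedge\sigma_g$ is therefore at most $T\times(\partial+tL)$. For general $g\in T$, the form $\sigma_g$ has slope at most $t$.
\end{proof}

From now on $G$ is $A_5$ or $F_{20}$. It contains no transposition, and its odd elements are $4$-cycles. Let $Y=\bA^5/G$, mapped to the space of monic quintics by $f=\prod(X-x_i)$. Let $Y^*$ be the normalisation of the space $\bA^6$ of binary quintics in $\bQ(Y)(a_0)$, where $a_0$ is the leading coefficient. Where $a_0\ne0$ it is $\mathbb G_m\times Y$. The group $\Aff$ acts on $Y$, and $\mathrm{GL}_2$ acts on $Y^*$. Every quintic that we wish to count lifts to a rational point of $Y$ or $Y^*$, for one of the two choices of $G$.

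Call a closed subvariety $W\subseteq Y$ \emph{admissible} if it is geometrically irreducible and $\Aff$-invariant, and its rational points with $f$ irreducible are Zariski dense. Write $K=\bC(W)$, let $V\subseteq\bC^5$ be a component of the preimage of $W$, and let $M\le G$ be the Galois group of $\bC(V)/K$. Call $W$ \emph{M\"obius} if the closure of $V$ in $(\bP^1)^5$ is $\mathrm{PGL}_2$-invariant. In that case let $W^*$ be the closure of $\mathbb G_m\times W$ in $Y^*$.

\begin{prop}\label{PA}
If $W$ is admissible, and does not consist of de Moivre quintics, then $a(W)<7/4$.
\end{prop}

\begin{prop}\label{PB}
If $W$ is admissible and M\"obius, then $a(W^*)\le2$.
\end{prop}

To deduce Theorem \ref{structure}, let $\mathcal P$ be the set of rational points of $Y$ lying over irreducible integer quintics that are not of the shape \eqref{dM}. We show by noetherian induction that each closed $W\subseteq Y$ contains $O(H^{7/4-\delta})$ of them up to height $H$, for some $\delta=\delta(W)>0$. We may assume that $W$ is irreducible of positive dimension and that $\mathcal P\cap W$ is dense. Then $W$ is geometrically irreducible, and the closure of $\Aff\cdot W$ is admissible. Proposition \ref{PA} and Lemma \ref{sweep} give $a(W)<7/4$, and Lemma \ref{count} leaves only a proper closed subset. The same argument with $Y^*$, $\mathrm{GL}_2$ and Proposition \ref{PB} gives the upper bound in Theorem \ref{binary}.

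\subsection{The simplest cases}

Let $W$ be admissible. For a prime of $K$, put $\lambda_i=(-v(x_i))_+$, and number the roots so that $\lambda_1\ge\cdots\ge\lambda_5$. By Gauss's lemma, $h=\lambda_1+\cdots+\lambda_5$.

\begin{lemma}\label{cone}
If $W$ is M\"obius and has a form $\sigma$ with $A(\sigma)\ge1-2h$ at every prime, then $a(W^*)\le2$.
\end{lemma}

\begin{proof}
Consider $\sigma^*=a_0\,da_0\wedge\sigma$. Let a prime of $K(a_0)$ restrict to $k\ge0$ times a prime of $K$. Let $e=v(a_0)-h$ be the least order of a coefficient of $a_0f$. Then $A(\sigma^*)\ge2e+k$. If $e=k=0$ then $A(\sigma^*)=1$. So $\sigma^*$ has slope at most $2$.
\end{proof}

Write $\Omega=dx_1\wedge\cdots\wedge dx_5$.

\begin{lemma}\label{contract}
If $\dim W=5$, let $\sigma=\Omega$. If $\dim W=4$, let $\sigma$ be the restriction to $V$ of the contraction of $\Omega$ with $\xi=\sum P(x_i)\partial/\partial x_i$, where $P\in\bC[W][X]$, and assume that $\sigma\ne0$. Then $\sigma$ is a form on $W$, and $A(\sigma)\ge1$ at finite primes.
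\end{lemma}

\begin{proof}
The group $M$ acts on $\sigma$ by the sign character, so $\sigma^2$ descends to $W$. At a finite prime $A(\sigma)>0$. By considering the action on the leading term, $A(\sigma)$ lies in $\bZ$ or in $\frac12+\bZ$ according as the inertia generator is even or odd. In the odd case it is a $4$-cycle, say on $x_1,\ldots,x_4$. For $j=2,3,4$, the difference $y_j=x_j-x_1$ then has order at least $1/4$, and it divides $\xi(y_j)$. Using $x_1,y_2,y_3,y_4,x_5$ as coordinates gives $A(\sigma)\ge3/4$, whence $A(\sigma)\ge3/2$.
\end{proof}

The group $M$ is normal in the Galois group of $f$ over $\bQ(W)$, which is transitive of prime degree. So $M$ is trivial or transitive. If it is trivial, a wedge of root differentials has slope at most $1$ and satisfies the hypothesis of Lemma \ref{cone}. \emph{We assume henceforth that $M$ is transitive.}

If $\dim W=5$ then $\Omega$ has slope at most $1$. Given any prime, the functions $z_i=1/(x_i-\gamma)$ have no poles for a general $\gamma\in\bC$. The proof of Lemma \ref{contract} applies to them, and gives $A(\Omega)\ge1-2h$. If $\dim W=2$ then $V$ is the closure of an orbit, so an affine map permutes the roots cyclically and $f=(X+c)^5+t$. Only dimensions $3$ and $4$ remain.

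\section{Binary quintics}\label{bin}

In this section $W$ is M\"obius. If $\dim W=3$ then a M\"obius transformation permutes the roots cyclically, so $W^*$ is a finite cover of the variety of sums of two fifth powers. That variety is the birational image of the rank two bundle
\[
\mathcal E=\{(Q,F):Q(\partial_X,\partial_Y)F=0\}=\ker(\cO^6\to\cO(1)^4)
\]
over the plane of binary quadratic forms $Q$. The canonical bundle of the total space is the pullback of $\cO(-3+4)$. A section of $\cO(1)$ gives a regular form that is a constant volume form along each fibre, and this has slope at most $2$. Proposition \ref{PB} now follows from the next result, whose second assertion is needed in \S\ref{four}.

\begin{prop}\label{mob}
If $W$ is M\"obius and $\dim W=4$, then $a(W^*)\le2$ and $a(W)\le3/2$.
\end{prop}

\subsection{The curve of moduli}

The cross-ratios of the roots generate the function field of a smooth projective curve $\tilde\Gamma$. The kernel of the action of $M$ on $\tilde\Gamma$ is trivial or transitive. If it were transitive, the cross-ratios would be those of a regular pentagon. So $\tilde\Gamma\to\Gamma=\tilde\Gamma/M$ has group $M$. Let $e_P$ be the ramification index over $P\in\Gamma$.

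There is a unique $\bP^1$-bundle $\mathcal R\to\tilde\Gamma$ with sections $S_1,\ldots,S_5$ that have the given cross-ratios and no three of which meet. Locally it is obtained by rescaling the smallest disc containing three of the points. By uniqueness $M$ acts on $\mathcal R$. For $\tilde P$ above $P$, put
\[
n_P=e_P^{-1}\sum_{i<j}(S_i\cdot S_j)_{\tilde P}.
\]
Some $n_P$ is positive, since the cross-ratios are not all constant. If $e_P=5$ then $n_P=0$, because a $5$-cycle preserves no non-empty set of disjoint pairs.

For a form $\alpha$ on $\Gamma$, define
\[
\sigma=\Delta^{1/4}\,\frac{dx_1\wedge dx_2\wedge dx_3}{(x_1-x_2)(x_2-x_3)(x_3-x_1)}\wedge\alpha.
\]
The fraction takes the value $\pm1$ on the three vector fields $\sum_i x_i^k\partial/\partial x_i$, where $k=0,1,2$. Up to sign, $\sigma$ is therefore independent of the choice of three roots, and it is a form on $W$.

Fix a prime $v$ of $K$, with restriction $y\ord_P$ to $\bC(\Gamma)$, where $y\in\bZ_{\ge0}$. Its inertia group has order $e_P/\gcd(e_P,y)$. Put $z_i=1/(x_i-\gamma)$ for a general constant $\gamma$, so that $v(z_i)=\lambda_i$. Replacing the $x_i$ by the $z_i$ gives a form $\sigma'$, with
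\begin{equation}\label{shift}
A(\sigma)=A(\sigma')-2h.
\end{equation}
Write
\[
d_{ij}=v(z_i-z_j),\qquad\mu=\min d_{ij},\qquad\Xi=\frac12\sum_{i<j}d_{ij}-\mu.
\]
Choose $j$ with $d_{1j}=\mu$, and a third index $l$. The fraction formed from $z_1,z_j,z_l$ is
\[
\pm\frac{dz_1}{z_1-z_j}\wedge d\log(z_1-z_l)\wedge d\log(z_j-z_l),
\]
so
\begin{equation}\label{Asig}
A(\sigma')\ge\lambda_1+y(1+\ord_P\alpha)+\Xi.
\end{equation}

Let $R$ be the largest $s$ such that some disc $\{v(z-z_0)\ge s\}$ contains at least three of the $z_i$. For $0<s\le R$, let $k(s)$ be the number in that disc. Rescaling the last disc gives the pullback of $\mathcal R$. Each unit of rescaling lowers the total order of contact by $\binom k2-\binom{5-k}2$, which is $2$, $6$ or $10$. As $k(s)=5$ exactly when $s\le\mu$, we obtain
\begin{equation}\label{Xi}
\Xi=\frac{yn_P}2+\int_0^R\varrho(k(s))\,ds,\qquad\varrho(3)=1,\quad\varrho(4)=3,\quad\varrho(5)=4.
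\end{equation}
The integral is at least $\lambda_3+\lambda_4+\lambda_5$.

Call $w\le1+n_P/2$ a \emph{weight} at $P$ if $y(1-w)+\Xi\ge1$ for every $v$ above $P$, that is, with $y\ge1$. The following are weights.
\begin{enumerate}
\item[(i)] $w=n_P/2$. This is immediate from \eqref{Xi}.
\item[(ii)] $w=\frac12,\frac12,\frac34,\frac45$ when $e_P=2,3,4,5$ respectively. Indeed, if inertia at $v$ has order $e$, then $d_{ij}\ge1/e$ whenever $i,j$ lie in one cycle. This gives $\Xi\ge\frac12,\frac12,\frac34,\frac45$ for $e=2,3,4,5$, which deals with $y<e_P$. For $y\ge e_P$ we have $y(1-w)\ge1$.
\item[(iii)] $w=(1+n_P)/2$, when $e_P=2$ and the two pairs of sections interchanged by inertia do not both meet over $\tilde P$. By \eqref{Xi} only $y=1$ needs comment. Then both pairs of $z_i$ are congruent, so $R\ne0$, and hence $R\ge1/2$.
\end{enumerate}
Let $w_P$ be the largest of these.

Suppose that $\Gamma$ has positive genus, or that $\sum w_P\ge2$. Then we can choose $\alpha$ with $\ord_P\alpha\ge-w_P$ for all $P$. By \eqref{Asig} and \eqref{Xi},
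\[
A(\sigma')\ge\lambda_1+\lambda_3+\lambda_4+\lambda_5\ge h/2.
\]
Moreover $A(\sigma')\ge1$. For $y\ge1$ this is the definition of a weight. If $y=0$ then $v$ is unramified, so $\Xi$ is an integer by \eqref{Xi}. Either $\Xi\ge1$, or the $z_i$ are pairwise incongruent and $\sigma'$ is regular. In this case Proposition \ref{mob} follows from \eqref{shift} and Lemma \ref{cone}.

\subsection{Three branch points}

We may now assume that $\Gamma=\bP^1$ and $\sum w_P<2$. By (ii) there are at most three branch points. If there were two, then $M=C_5$, and an unramified point with $n_P\ge1$ would bring the sum to at least $\frac85+\frac12$. So there are three, and at most one has $e_P\ge4$.

The triangle groups of types $(2,2,e)$ with $e\le4$ and $(2,3,3)$ have order prime to $5$. The one of type $(3,3,3)$ is solvable, whereas a subgroup of $G$ with order divisible by $15$ is $A_5$. Orders $3$ and $4$ do not both occur in $G$. Hence exactly one branch point has $e_P=5$, and either $M=A_5$, or the type is $(2,2,5)$ and $M=D_5$.

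Suppose that $M=A_5$. Then the cover is Galois over $\bQ$ with group $A_5$, and the point with $e_P=5$ is rational. We apply the usual branch cycle argument. The decomposition group there acts on the inertia group $C_5$ through the cyclotomic character, which has order $4$. This is impossible, as the normaliser of $C_5$ in $A_5$ is $D_5$.

So $M=D_5$ and $\tilde\Gamma=\bP^1$. The weights in (ii) already total $9/5$. It follows that $n_P$ vanishes except possibly at the two points with $e_P=2$, where $n_P\le1$. By (iii), at a point with $n_P>0$ both interchanged pairs meet. A reflection then fixes three points of a fibre of $\mathcal R$, and so fixes that fibre pointwise.

If $\mathcal R$ were $\tilde\Gamma\times\bP^1$, this reflection would act trivially on the second factor. So would its conjugates, and hence all of $M$. All five sections would then meet over a fixed point of $C_5$, which is absurd. Thus $\mathcal R$ has an $M$-invariant section $S_0$ with $S_0^2=-e<0$.

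The sections $S_1,\ldots,S_5$ have equal self-intersections, so they are numerically equivalent. Hence
\[
10S_1^2=\sum_{1\le i<j\le5}S_i\cdot S_j=10\sum_Pn_P\le20.
\]
Since $S_i^2=e+2S_i\cdot S_0$, we find that $e\le2$ and that each $S_i$ misses $S_0$. With $S_0$ placed at infinity, the differences of the roots are sections of $\cO(e)$, so they span at most three dimensions. The linear relations between them form a non-zero subrepresentation of the standard representation of $D_5$, which is a sum of two irreducible planes. The roots therefore have the shape $-c+\zeta^jr+\zeta^{-j}r'$. In other words, there is $x_0\in K$ such that the $1/(x_i-x_0)$ are the roots of a de Moivre quintic.

\subsection{Transforms of de Moivre quintics}

Write $a_0f=\sum b_j(X-x_0)^j$. Then $\sum b_jX^{5-j}$ is $b_0$ times a polynomial \eqref{dM}. With $p^4=b_0$, $q=pc$ and $w=p^2u$, we have
\[
(b_0,\ldots,b_4)=\bigl(p^4,\ 5p^3q,\ 5p^2(2q^2-w),\ 5pq(2q^2-3w),\ 5(w-\gamma_+q^2)(w-\gamma_-q^2)\bigr),
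\]
where $\gamma_\pm=(3\pm\sqrt5)/2$. We claim that, on the threefold in $\bA^5$ with this parametrisation,
\[
\omega=db_0\wedge dc\wedge du=4\,dp\wedge dq\wedge dw
\]
has slope at most $1$. As $A(\omega)$ is an integer, at finite primes we need only $A(\omega)>0$. Put $k=\max\{0,-v(p),-v(q),-v(w)/2\}$. If $4k\le h$ then \eqref{wedge} suffices. If $4k>h$ then $v(p)>-k$, and the formula for $b_4$ forces $v(q)=-k$ and $v(w-\gamma_\pm q^2)\ge2k-h$ for one sign. The formula for $b_3$ now gives $v(p)\ge3k-h$. Hence $A(\omega)\ge4k-2h>-h$, proving the claim.

We use $dx_0\wedge db_5\wedge\omega$ on $W^*$, and $dx_0\wedge\omega$ on $W$, where $a_0=1$. At primes with $v(x_0)\ge0$, the $b_j$ have the same largest pole order as the coefficients of $a_0f$. There \eqref{product} gives the conditions for slopes $2$ and $1$ respectively.

At the other primes put $z=1/x_0$, and write $a_0X^5f(1/X)=\sum b_j'(X-z)^j$. The $b_j'$ have the same shape as the $b_j$, with
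\[
b_0'=z^5b_0,\qquad c'=x_0-x_0^2c,\qquad u'=x_0^4u,\qquad b_5'=\sum b_j(-x_0)^j.
\]
Consequently
\[
dx_0\wedge db_5\wedge\omega=\pm z^4\,dz\wedge db_5'\wedge\omega',\qquad dx_0\wedge\omega=\pm\,d\log z\wedge\omega'.
\]
The required bounds follow as before, except for the second form at finite primes. There $1=\sum b_j'(-z)^j$, so $b_0'$ is a unit, $c'$ and $u'$ have no poles, and
\[
A(d\log z\wedge\omega')\ge v(b_0'-1)\ge v(z)\ge1.
\]
This completes the proof of Propositions \ref{mob} and \ref{PB}.

\section{Threefolds}\label{three}

Here we prove Proposition \ref{PA} when $\dim W=3$.

\subsection{A homogeneous form}

Let $\bar x$ be the mean of the roots, and write $f(X+\bar x)=X^5+b_2X^3+\cdots+b_5$. As $f$ is irreducible over $K$ we have $b_5\ne0$, and as $\dim W=3$ some other $b_k$ is non-zero. So there is a translation-invariant $T\in K$ that is homogeneous of degree $1$ in the roots. Then $K=\bC(\Gamma)(T,\bar x)$, where now $\Gamma$ is the curve whose function field consists of the $\Aff$-invariants. The polynomial $F=X^5+\sum b_kT^{-k}X^{5-k}$ is irreducible over $\bC(\Gamma)$.

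Define a $\bQ$-divisor $D$ on $\Gamma$ by
\[
D_P=-\min_k k^{-1}\ord_P(b_kT^{-k}).
\]
Let $q_P\le5$ be the denominator of $D_P$, and call $P$ \emph{fractional} if $q_P>1$. Let $\tau$ be a uniformiser at $P$. Multiplying the roots of $F$ by $\tau^{D_P}$ gives a polynomial $F_P$ over $\bC[[\tau^{1/q_P}]]$, whose reduction is not $X^5$. When $b_k\ne0$, the corresponding coefficient of $F_P$ has order congruent to $kD_P$ modulo $1$, and these orders sum over $P$ to $kd$, where $d=\deg D$. We have $d>0$, since the roots of $F$ are not constant up to scaling. Let $\nu_{ij}$ be the orders of the differences of the roots of $F_P$. The same reasoning applied to the discriminant gives
\begin{equation}\label{disc}
\sum_{i<j}\nu_{ij}\le10d.
\end{equation}
If $P$ is fractional and the reduction of $F_P$ has a root of multiplicity at least $3$, then $q_P=2$ and the reduction is $X^3(X^2+b)$ with $b\ne0$.

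Consider
\[
\sigma=T^B\,d\bar x\wedge d\log T\wedge\alpha,
\]
where $B\ge1$ is rational and $\alpha$ is a form on $\Gamma$ satisfying
\begin{equation}\label{cP}
1+\ord_P\alpha+BD_P\ge c_P:=\max\{1/q_P,\ 1-B/q_P\}\qquad(P\in\Gamma).
\end{equation}
Let $v$ be a prime of $K$ restricting to $y\ord_P$, and put $\xi=\min_iv(x_i-\bar x)=v(T)-yD_P$. In $\sigma$ we may replace $d\bar x$ by $dx_5$, so
\[
A(\sigma)\ge B\xi+yc_P-\lambda_5.
\]

At a finite prime we have $\xi\ge0$ and $A(\sigma)\ge1$. Indeed, if $y=\xi=0$ then $\sigma$ is regular. If only $y$ vanishes then $\xi\ge1$, and if only $\xi$ vanishes then $q_P\mid y$. Otherwise $y\ge1$ and $\xi\ge1/q_P$.

At an infinite prime with $\xi\ge0$ we have $A(\sigma)\ge-h/5$. If $\xi<0$, rescale $v$ so that $\xi=-1$, and put
\[
\Lambda=\sum_{i\le4}(-v(x_i-x_5))_+=\sum_{i\le4}(1-y\nu_{i5})_+.
\]
Then $1\le\Lambda\le h-\lambda_5$. To prove that $a(W)<7/4$, it is therefore enough to show that
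\begin{equation}\label{goal}
B-y/q_P<\tfrac74\Lambda.
\end{equation}

If $\Gamma$ has positive genus, take $B=1$, and let $\alpha$ be $(b_5T^{-5})^{1/5}$ times a holomorphic differential. Then \eqref{goal} is clear. So suppose that $\Gamma=\bP^1$. Now \eqref{cP} can be satisfied whenever
\begin{equation}\label{Bdef}
Bd+\sum_P\frac{\min\{q_P-1,B\}}{q_P}\ge2,
\end{equation}
and we take the least such $B\ge1$. We claim that
\begin{equation}\label{Bbound}
B\le1+1/d.
\end{equation}
This is clear if $d\ge1$. Otherwise there is a fractional point, and $(1+1/d)/5\ge1-d$. If there is just one then $d\ge1/q_P$, so for $B=1+1/d$ it contributes at least $1-d$ to \eqref{Bdef}. If there are several then each contributes at least $\min\{1/2,1-d\}$. This proves \eqref{Bbound}.

\subsection{The case $B>5$}

If $B>4$ then $B=\chi/d$, where $\chi=2-\sum(1-1/q_P)$. Let $q$ be the largest $q_P$. The constant term of some $F_P$ has positive order, so $5d\ge1/q$. With three or more fractional points we would have $\chi\le1/q$, and so $B\le5$.

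Thus, when $B>5$, we may change $T$ so that $D$ is supported on two points, with denominators $q_1\le q_2$. Write $d=p/(q_1q_2)$. Then $B=(q_1+q_2)/p$, so $p=1$ and $q_1+q_2\ge6$. It follows that $\bigoplus_kH^0(\lfloor kD\rfloor)T^k$ is a polynomial ring on generators of coprime degrees $q_1,q_2$. It contains $b_5\ne0$, which excludes $(3,4)$, so $q_2=5$. Hence $K=\bC(\bar x,r,b_5)$ for some $r$, with $b_2,b_3,b_4\in\bC[r]$. The geometric monodromy group of the pencil $f+t$ therefore lies in $G$.

If $G=A_5$ then $\Delta(f+t)$ is $5^5$ times the square of a monic polynomial in $t$. This is a closed condition, so it holds at every point of $W$. At a rational point with $f$ irreducible it makes $\Delta(f)$ five times a non-zero square, a contradiction.

If $G=F_{20}$ then, by Riemann--Hurwitz, the polynomial $f$ has either one finite branch point, or two with cycle type $(2,2,1)$. Up to affine changes on both sides, it is then $X^5$ or the Chebyshev polynomial. So $W$ consists of de Moivre quintics.

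\subsection{The case $B\le5$}

Now \eqref{goal} holds if $\Lambda\ge3$. Suppose that $\Lambda<3$. Then $y>0$, and the fifth root of $F_P$ reduces to a root of multiplicity $m\in\{3,4\}$, with $\Lambda\ge5-m$. Renumber the other roots so that $0=\nu_{15}\le\nu_{25}\le\nu_{35}\le\nu_{45}$.

First let $P$ be fractional, so that $q_P=2$ and $m=3$. Then \eqref{goal} is clear if $B\le7/2$. If $B>7/2$ then $P$ is not the only fractional point, for otherwise $d\ge1/2$ and $B\le3$. So \eqref{Bdef} gives $d<2/7$. The order of the constant term of $F_P$ lies in $\frac12+\bZ$ and is at most $5d<3/2$, so it is $1/2$. The cubic factor of $F_P$ is then Eisenstein, and $\nu_{35}=\nu_{45}=1/6$. Hence $y/2\ge\frac32(4-\Lambda)$, which gives \eqref{goal}.

Now let $q_P=1$. By the ultrametric inequality and \eqref{disc},
\[
3(\nu_{25}+\nu_{35})\le3\nu_{25}+2\nu_{35}+\nu_{45}\le10d.
\]
Also $\Lambda\ge3-y(\nu_{25}+\nu_{35})$, so $y\ge3(3-\Lambda)/(10d)$. By linearity in $\Lambda\in[1,3]$, we obtain \eqref{goal} provided that
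\begin{equation}\label{test}
B-\frac3{5d}<\frac74.
\end{equation}
This follows from \eqref{Bbound} if $d>8/15$, so assume that $d\le8/15$.

Suppose that there are at least two fractional points. Then $B\le\max\{1/d,5/2\}$. If $B\le4$, the left side of \eqref{test} is at most $\max\{2B/5,11/8\}\le8/5$. If $B>4$ then $Bd=\chi\le5/6$, because $\chi=1$ would require exactly two fractional points, both of denominator $2$, making $d$ an integer. The left side of \eqref{test} is then at most $7B/25\le7/5$.

Finally, suppose that there is one fractional point. We may arrange that $D=d\cdot\infty$ and that $P$ is $\tau=0$. Then $F\in\bC[\tau,X]$ has degree at most $5d$ in $\tau$. Let $r$ be the root of multiplicity $m$ at $\tau=0$. By irreducibility $F(\tau,r)\ne0$.

If $d<2/5$ then $F(\tau,r)$ has a simple zero, so the $m$ roots differ pairwise to order $1/m$. Hence $\Lambda\ge4-3y/4$, and \eqref{goal} follows. If $2/5\le d\le8/15$ then $B\le7/2$, so we may assume that $\Lambda<2$ and $m=4$. The mean of the four roots differs from $r$ to order at least $1$, whilst $F(\tau,r)$ has order at most $2$. Therefore $\nu_{25}\le1/2$ and $\Lambda\ge2-y/2$, giving
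\[
B-y\le2\Lambda-\tfrac12<\tfrac74\Lambda.
\]
This completes the case $\dim W=3$.

\section{Fourfolds}\label{four}

Here we prove Proposition \ref{PA} when $\dim W=4$.

\subsection{The conormal quadratic}

Let $\theta_i$ be the restriction to $V$ of the contraction of $\Omega$ with $\partial/\partial x_i$. By $\Aff$-invariance, $\sum\theta_i=\sum x_i\theta_i=0$. Hence
\[
\sum_i\theta_i\,\frac{f(X)}{X-x_i}=\Psi_2X^2+\Psi_1X+\Psi_0,\qquad\Psi_2=\sum_ix_i^2\theta_i.
\]
If $\Psi_2=0$ then $\sum x_i^2\partial/\partial x_i$ is tangent to $V$, so $W$ is M\"obius and Proposition \ref{mob} applies. Assume then that $\Psi_2\ne0$, and put
\[
\psi(X)=X^2+(\Psi_1/\Psi_2)X+\Psi_0/\Psi_2\in K[X].
\]
We have $\theta_i=\Psi_2\,\psi(x_i)/f'(x_i)$, so Cramer's rule gives
\begin{equation}\label{conormal}
\sum_i\frac{\psi(x_i)}{f'(x_i)}\,dx_i=0\quad\text{on }V.
\end{equation}

By Lemma \ref{contract}, we have $A(\Psi_j)\ge1$ at finite primes; here $A(0)=\infty$. At infinite primes we have
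\begin{equation}\label{Psi}
A(\Psi_j)\ge-2h,\qquad A(\Psi_2)\ge-h-\lambda_1,\qquad A(\Psi_2)>-2h.
\end{equation}
The first two follow from $A(\theta_i)\ge\lambda_i-h$. The third follows from the second unless $\lambda_1=h$. In that case $x_2,\ldots,x_5$ have no poles, so $A(\theta_1)>0$, and again every term of $\Psi_2$ has $A>-2h$.

\begin{lemma}
The roots of $\psi$ are distinct.
\end{lemma}

\begin{proof}
The Jacobians of the curves $y^2=f(x)$ sweep out an irreducible surface $\Sigma$ in the Siegel threefold $\mathcal A_2$. The periods $\tau_{11},\tau_{12},\tau_{22}$ are local coordinates on the space of five distinct points modulo $\Aff$. The left side of \eqref{conormal} is the covector corresponding to the quadratic differential $\psi\,dx^2/y^2$. By Rauch's form of the Kodaira--Spencer isomorphism, $d\tau_{jk}$ corresponds to a constant multiple of the product $\omega_j\omega_k$ of normalised holomorphic differentials.

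Suppose that $\psi$ is a square. Then the preimage of $\Sigma$ in Siegel space has conormal
\begin{equation}\label{null}
u_1^2\,d\tau_{11}+2u_1u_2\,d\tau_{12}+u_2^2\,d\tau_{22}
\end{equation}
at a general point, for some $u_1,u_2$. Its Gauss map has rank at most $1$. So it is developable, and contains a piece of a complex line through a general point.

The Ax--Lindemann theorem of Pila and Tsimerman \cite{PT} states that a maximal irreducible algebraic subset of the preimage of a subvariety of $\mathcal A_g$ is weakly special. A general point of $\Sigma$ therefore lies on a weakly special subvariety of $\Sigma$ of positive dimension. As $\mathrm{PGSp}_4$ is simple, this is contained in a proper special subvariety of $\mathcal A_2$. There are only countably many of those, so $\Sigma$ is special, and hence is a Humbert surface. For a suitable marking it is given by $a\tau_{11}+b\tau_{12}+\tau_{22}=0$ with $b^2-4a>0$; see \cite[Chapter IX]{vdG}. This contradicts \eqref{null}.
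\end{proof}

The rational map $\psi:W\dashrightarrow\bP^2$ is $\Aff$-equivariant, so it is dominant. Let $W_0$ be the closure of a component of a general fibre. Then $\Aff\times W_0\to W$ is dominant, of degree at most $2$. In particular, $f$ is irreducible over $\bC(W_0)$.

\subsection{Balancing two estimates}

Suppose that $a(W_0)\le1$. We use weak positivity in the following form \cite[Theorem 3.4]{CP}. Let $\mathcal X\to Z$ be a fibration of smooth projective varieties, smooth outside a normal crossing divisor whose preimage has normal crossings. Let $\Theta$ be a reduced normal crossing divisor whose components dominate $Z$. If $K_{\mathcal X}+\Theta$ is pseudoeffective on the general fibre, then $K_{\mathcal X/Z}+\Theta$ is pseudoeffective.

After blowing up, we may take $\mathcal X$ to be a model of $W$, and $\mathcal X\to Z\to\bP^2$ a birational model of the Stein factorisation of $\psi$. Let $N$ be the pullback of a line. Split $\partial$ into its horizontal and vertical parts $\partial_{\rm h}$ and $\partial_{\rm v}$, and let $\Theta$ be the sum of $\partial_{\rm h}$ and a general member of $|L|$. As $K_Z$ exceeds the pullback of $K_{\bP^2}$, the class
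\begin{equation}\label{first}
K_{\mathcal X}+\partial_{\rm h}+L+3N
\end{equation}
is pseudoeffective.

On the other hand, the forms $\Psi_j$ have slope at most $2$ and define the map $\psi$. So
\begin{equation}\label{second}
K_{\mathcal X}+\partial+2L-N-\Phi\sim_\bQ0,
\end{equation}
where $\Phi\ge0$ is their fixed part. By the strict inequality in \eqref{Psi}, a component of $\partial$ that is absent from $\Phi$ maps into the line $\Psi_2=0$, and so is vertical. Hence $3\Phi+\partial_{\rm v}\ge\eta L$ for some $\eta>0$. Adding three times \eqref{second} to \eqref{first}, we find that $4(K_{\mathcal X}+\partial)+(7-\eta)L$ is pseudoeffective. Thus $a(W)<7/4$.

\subsection{Cylinders}

It remains to treat the case $a(W_0)>1$.

\begin{lemma}
The normalisation of $W_0$ is $\bA^2$, with coordinates $s,t$ such that $f=F+t\phi$. Here $F\in\bC[s][X]$ is a monic quintic, and $\phi\in\bC[X]$ is monic of degree at most $4$.
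\end{lemma}

\begin{proof}
On a model $\mathcal X$ of $W_0$, the class $K_{\mathcal X}+\partial+L$ is not pseudoeffective. Run the minimal model program for it \cite{KM}. A curve $C$ contracted in a birational step has $C^2<0$ and $(K_{\mathcal X}+\partial)\cdot C\ge-1$. For $C\not\subseteq\partial$ this holds because $K_{\mathcal X}\cdot C\ge-1$. For $C\subseteq\partial$ it follows from adjunction, since $\partial$ is connected and is not equal to $C$. Hence $L\cdot C=0$, and the morphism to $\bP^5$ survives each step.

The program cannot end in a conic bundle, since a general fibre $C$ would satisfy $(K_{\mathcal X}+\partial+L)\cdot C\ge-2+1+1$. It therefore ends with a surface of Picard number one on which $-(K_{\mathcal X}+\partial+L)$ is ample. A general $C\in|L|$ then has $2g(C)-2+\partial\cdot C<0$, so $C$ is rational and $\partial\cdot L=1$. As $H^1(\cO_{\mathcal X})=0$, we get $h^0(L)=d+2$, where $d=L^2$.

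So $\mathcal X$ is a surface of minimal degree, of Picard number one, containing the line $\partial$. It is a plane or a cone over a rational normal curve \cite{EH}. The complement of $\partial$ is $\bA^2$, and $H^0(L)$ is spanned by $1,s,\ldots,s^d,t$.
\end{proof}

Over $\overline{\bC(s)}$, the function $\rho=F/\phi$ has degree $5$ and monodromy in $G$. In particular, \emph{every simple critical point shares its critical value with another critical point.}

Suppose that the poles of $\rho$ had multiplicities $(5)$ or $(4,1)$. By Riemann--Hurwitz there would be at most two finite branch points. There are only finitely many such functions up to affine changes on both sides, so $W$ would have dimension at most $3$. The multiplicities are therefore $(3,1,1)$, $(2,2,1)$ or $(1,1,1,1,1)$.

On $W_0$ the identity \eqref{conormal} holds with a constant polynomial $\psi$. A dot denotes differentiation in $s$.

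\begin{lemma}
We have $\deg\phi\ne4$.
\end{lemma}

\begin{proof}
Suppose otherwise. Changing $t$, we may assume that $F$ has no $X^4$ term. Let $s^kg(X)$ be its leading term in $s$, so that $k\ge1$ and $\deg g\le3$. We work with Puiseux series at $s=\infty$, and with a non-archimedean absolute value for which $|s|>1$.

Restrict \eqref{conormal} to the curve $t=\theta s^k$, where $\theta\in\bC$ is very general, and evaluate it on $s^{k+1}d/ds$. One root is asymptotic to $-\theta s^k$, and its term tends to $-k/\theta$. The others tend to the roots of $g+\theta\phi$. A root with a simple limit contributes $0$ in the limit. So $g+\theta\phi$ has a multiple root $\beta$. This is a common multiple root of $g$ and $\phi$, and is unique.

Let $g_2$ and $\phi_2$ be the coefficients of $(X-\beta)^2$ in $g$ and $\phi$. If $g_2\ne0$ then exactly two roots tend to $\beta$, with a difference of order $s^{-\nu}$, where $\nu\in\bQ$. Together they contribute $-\nu\psi(\beta)/(g_2+\theta\phi_2)$, so
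\[
k(g_2+\theta\phi_2)+\nu\psi(\beta)\theta=0.
\]
This is possible for only countably many $\theta$. Therefore $g$ is a multiple of $(X-\beta)^3$. After an affine change and a further shift of $t$, we have
\[
\phi=X^p(X-1)^{4-p},\quad p\in\{2,3\},\qquad F=X^5+UX^3+\cdots,
\]
where $|U|>1$ and the omitted coefficients are smaller than $U$.

Write $\rho=\rho_0+u_1X^{-1}+\cdots+u_pX^{-p}$, with $\rho_0$ regular at $0$. Then $u_j\in\bC[s]$, $|u_j|<|U|$ and $u_p\ne0$. The reduction of $\rho_0/U$ is $X^3/\phi$, so $|\rho_0'(0)|=|U|$. Newton polygons locate the six critical points with finite critical values. Two are simple, with $X\sim\pm\sqrt U$ and values $\sim\pm2\sqrt U$. There are $p+1$ with $0<|X|<1$, which we call \emph{small}. If $p=2$, the last is simple, with $X\sim-1$ and value $\sim-U/4$. So each critical point that is not small shares its value with a small one.

Let $\epsilon<1$ be the largest absolute value of a small critical point, and call those attaining it \emph{outer}. Then $|u_j|\le|U|\epsilon^{j+1}$, so the outer critical values are within $|U|\epsilon$ of $\rho_0(0)$. As $\rho'$ has no $X^{-1}$ term, there are at least two outer points, counted with multiplicity. If there are exactly two then
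\[
|u_1|=|U|\epsilon^2,\qquad|u_j|<|U|\epsilon^{j+1}\quad(j\ge2),
\]
both are simple, and their values differ by an element of absolute value $|U|\epsilon$.

If $p=3$ then $|\rho_0(0)|=|U|$. The small points with values $\sim\pm2\sqrt U$ are then not outer. So there are exactly two outer points, and neither shares its value with another critical point. This is a contradiction.

If $p=2$ then $|\rho_0(0)|<|U|$, so the small point with value $\sim-U/4$ is not outer. The two outer values are therefore $\sim\pm2\sqrt U$, whence $\epsilon=|U|^{-1/2}$ and $|u_2|<1$. This is impossible for a non-zero polynomial in $s$.
\end{proof}

Write $f=X^5+a_1X^4+a_2X^3+\cdots$, and put $J=F'\phi-F\phi'$. Evaluating \eqref{conormal} on $\partial/\partial s$ gives
\[
\sum_i\psi(x_i)\dot F(x_i)/f'(x_i)^2=0.
\]
This says that the differential $\psi\dot F\,dX/J$ has trace zero under $\rho$. Its residues at the poles of $\rho$ therefore sum to zero, and the simple roots of $\phi$ contribute nothing.

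If $\deg\phi=3$ then $\phi$ has one double root $\beta$, and we obtain
\[
\frac{\dot a_1}2+\frac{\psi(\beta)}{\phi''(\beta)}\cdot\frac{\dot F(\beta)}{F(\beta)}=0.
\]
The first term is a polynomial in $s$, and the second vanishes at infinity. So $a_1$ is constant.

If $\deg\phi=2$ then its roots are simple. Let $\phi_1$ and $\psi_1$ be the linear coefficients of $\phi$ and $\psi$. Then $J=3X^6+(2a_1+4\phi_1)X^5+\cdots$, and the residue at infinity gives
\[
3\dot a_2+3\psi_1\dot a_1=(2a_1+4\phi_1)\dot a_1.
\]
So $a_1^2-3a_2$ is an affine function of $a_1$.

We now transport these relations to $W$ by the action of $\Aff$. Let $r,r'$ be the roots of $\psi$, and let $e_1,e_2$ be the first two elementary symmetric functions of the $x_i-r$. For some constants $c_0,c_1$, we have
\[
e_1=c_0(r'-r)\qquad\text{or}\qquad e_1^2=3e_2+c_1(r'-r)e_1+c_0(r'-r)^2.
\]
Consider an infinite prime of $K$. If $\lambda_1=\lambda_2$ then \eqref{Psi} gives $A(\Psi_2)\ge-3h/2$. If $\lambda_1>\lambda_2$, then either relation forces $r$ or $r'$ to have a pole of order at least $\lambda_1$. Some coefficient of $\psi$ then has such a pole, so the first inequality of \eqref{Psi} yields $A(\Psi_2)\ge\lambda_1-2h$. Averaging this with the second again gives $A(\Psi_2)\ge-3h/2$. Hence $a(W)\le3/2$.

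This completes the proof of Proposition \ref{PA}, and so of Theorem \ref{structure}.

\section{The main term and lower bounds}\label{lower}

\subsection{De Moivre quintics}

The coefficients of $X^4,\ldots,X$ in \eqref{dM} are
\[
a_1=5c,\qquad a_2=10c^2-5u,\qquad a_3=10c^3-15cu,\qquad a_4=5(c^4-3c^2u+u^2),
\]
and the constant term $a_5$ is free. If these are integers then $25a_3=15a_1a_2-4a_1^3$, so $c\in\bZ$. Then $5u$ and $5u^2$ are integers, so $u\in\bZ$. We count the pairs $(c,u)\in\bZ^2$ with $|a_1|,\ldots,|a_4|\le H$.

For real $c$, the condition $|a_4|\le H$ confines $u$ to at most two intervals. Their total length $\ell(c)$ is piecewise monotone and is $O(\min\{H^{1/2},H/c^2\})$. For $|c|\le H^{3/10}$ and $H$ large, the other three conditions follow automatically. For larger $|c|$, the ratio $u/c^2$ is close to $(3\pm\sqrt5)/2$, so $|a_3|\gg|c|^3$ and $c\ll H^{1/3}$. The number of pairs is therefore
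\[
\int_{-\infty}^\infty\ell(c)\,dc+O(H^{7/10})=\frac{\sqrt2}5\,I H^{3/4}+O(H^{7/10}),
\]
where $I$ is the area of the region $|w^2-z^4|\le1$. Here we have substituted $c=(4H/25)^{1/4}z$ and $u=\frac32c^2+(H/5)^{1/2}w$. The region $|w^2-z^4|\le T$ has area $IT^{3/4}$, and differentiating at $T=1$ gives
\[
\frac34I=2\int_0^\infty\frac{dz}{\sqrt{z^4+1}}+2\int_1^\infty\frac{dz}{\sqrt{z^4-1}}
=\frac{\Gamma(1/4)^2}{2\sqrt\pi}\Bigl(1+\frac1{\sqrt2}\Bigr).
\]
Each pair allows $2H+O(1)$ values of $a_5$. So there are $\kappa H^{7/4}+O(H^{17/10})$ integral de Moivre quintics of height at most $H$.

The discriminant of \eqref{dM} is $5^5(t^2-4u^5)^2$, which vanishes for at most two values of $a_5$. Otherwise the formula for the roots shows that $G_f\le F_{20}$. If $f$ is irreducible then $G_f=F_{20}$, as the discriminant is not a square. If $f$ is reducible then $G_f$ fixes a root $r\in\bZ$. This determines $a_5$ and satisfies $|r^5+a_1r^4+\cdots+a_4r|\le H$, an inequality with $O(H^{1/5})$ integer solutions uniformly in the coefficients. So only $O(H^{19/20})$ of our quintics are reducible. Theorems \ref{main} and \ref{solvable} now follow from Theorem \ref{structure}.

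\subsection{The other lower bounds}

For each $G$ in Theorem \ref{binary}, fix a quintic field whose Galois closure has group $G$. By Schanuel's theorem \cite{Sch}, it has $\gg H^2$ elements of relative height at most $H$, of which $O(H^{2/5})$ are rational. The others have primitive minimal polynomials of height $O(H)$. Hence $N_G^*(H)\gg H^2$, and Theorem \ref{binary} is proved.

The bound $N_{A_5}(H)\gg H^{3/2}$ is in \cite{BBM}. For $D_5$, Brumer's polynomial
\[
X^5+(t-3)X^4+(s-t+3)X^3+(t^2-t-2s-1)X^2+sX+t
\]
has group $D_5$ over $\bQ(s,t)$ \cite[Theorem 2.3.5]{JLY}. By Hilbert's and Chebotarev's theorems, suitable congruence conditions on $(s,t)$ modulo two primes force the factorisation types $(5)$ and $(2,2,1)$. Taking $|s|\le H/4$ and $|t|\le\sqrt H/2$ in these classes gives $N_{D_5}(H)\gg H^{3/2}$.

\end{document}
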